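\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem*{remark}{Remark}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\title{Random walks on the totally asymmetric exclusion process:\\ A locking principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random walks driven by the totally asymmetric simple exclusion process in equilibrium at density $\rho$. For an open set of jump rates, which includes uniformly elliptic ones, we prove that the walker locks to the second class particle: in a natural coupling their distance is tight, uniformly in time. The proof is a multiscale argument showing that the environment corrects the errors of the walker.

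It follows that the speed is exactly $1-2\rho$ throughout this set of rates, so a weak external force does not change it at all. The annealed fluctuations are of order $t^{2/3}$ and converge to the non-Gaussian law given by the KPZ scaling function. Given the environment, the walker is localized in a window of bounded size.
\end{abstract}

\noindent\textit{MSC2020.} Primary 60K37; secondary 60K35, 82C41.\\
\textit{Keywords.} Dynamic random environment, exclusion process, second class particle, coupling, KPZ fluctuations.

\section{Introduction}

A random walk in a dynamic random environment looks like an ordinary random walk on large scales, provided the environment forgets its past fast enough. \citet{RV13} proved this under a polynomial coupling condition, by passing the coupling on to the environment seen from the walker. They obtained a law of large numbers and a nondegenerate Brownian limit. In one dimension, the law of large numbers was later proved under nonuniform mixing by \citet{BHT20}.

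Conservative particle systems mix too slowly for these theories. They are the standard place to look for anomalous behavior; see the simulations and conjectures of \citet{AT12}. The limit laws available for a walker with fixed rates are nevertheless Gaussian. They apply when the walker outruns the density fluctuations [\citet{HS15}, \citet{HKT20}, \citet{CKR24}], or when the dimension is high [\citet{BV24}]. For asymmetric exclusion, a law of large numbers is known for walkers that are assumed to be sufficiently fast [\citet{ABHS25}]. \citet{CP26} treat independent particles with a drift, and leave the general law of large numbers on asymmetric exclusion open.

The question behind this paper is what a walker inherits from a conservative environment when it does not outrun it. For asymmetric environments there is a prediction from physics. There the walker is a passive particle sliding on a Kardar--Parisi--Zhang (KPZ) interface, and scaling arguments and simulations give a displacement of order $t^{2/3}$ [\citet{DK02}, \citet{NBM05}]. By analogy with the symmetric exclusion process, where the speed of the walker matches that of the density fluctuations for at most one density [\citet{CKR24}], one might expect this to need a finely tuned parameter.

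We show that for the totally asymmetric simple exclusion process (TASEP) it happens in an open phase, and we identify the limit law. Take a walker which mostly steps to the right on empty sites and to the left on occupied ones, and which makes arbitrary other jumps at a small rate. These other jumps may all point in the same direction. Their number grows linearly in time, but their effect does not accumulate: the walker stays at a tight distance from the second class particle. Hence its speed is the characteristic speed $1-2\rho$, whatever its rates, and it has the same $t^{2/3}$ scaling limit as that particle. To our knowledge this is the first non-Gaussian limit theorem for a uniformly elliptic walk with fixed rates on an exclusion process.

The closest earlier results concern exactly solvable models. An impurity in the TASEP, which takes part in the dynamics with its own two exchange rates, has speed $1-2\rho$ for a whole range of these rates [\citet{Mal96}, \citet{DE99}; see also \citet{CZ24}]. Two second class particles form a bound state [\citet{DJLS93}]. The log-gamma polymer gives rise to a particular walk in a correlated environment with exponent $2/3$ [\citet{GRSY15}]. In our setting the walker is passive and its rates are general functions of the environment. No invariant measure is known for the environment process, and exact solvability is used for the environment only. We do need the rate of the exceptional jumps to be small, and we do not treat symmetric or partially asymmetric exclusion.

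Section~\ref{sec:model} defines the model and the coupling. Section~\ref{sec:results} contains the main result, Theorem~\ref{thm:main}, and the limit theorems that follow from it. Section~\ref{sec:examples} specializes them to walkers that see only their own site. All proofs are in Section~\ref{sec:proofs}.

\section{The model}\label{sec:model}

\subsection{Environment}

Let $\Omega=\{0,1\}^{\bZ}$. The bond between the sites $x-1$ and $x$ is called bond $x$. Each bond carries an independent Poisson clock of rate one. When the clock of bond $x$ rings, a particle at $x-1$ moves to $x$ if that site is empty. This defines the TASEP $(\eta_t)_{t\ge0}$, whose generator we denote by $L^E$. The Bernoulli product measures $\nu_\rho$ are invariant. We write
\[
v:=1-2\rho,\qquad \chi:=\rho(1-\rho),\qquad \theta_x\eta(y):=\eta(y-x).
\]

\subsection{The random walker and its rates}

Fix a range $R\in\bN$ and a bound $\Lambda<\infty$. The jump rates are measurable functions $\alpha(\cdot,z):\Omega\to[0,\infty)$, $1\le|z|\le R$, with $\sum_z\alpha(\eta,z)\le\Lambda$. The pair $(\eta_t,X_t)$ is the Markov process with $X_0=0$ and generator
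\begin{equation}\label{eq:gen}
Lf(\eta,x)=L^Ef(\cdot,x)(\eta)+\sum_z\alpha(\theta_{-x}\eta,z)\,[f(\eta,x+z)-f(\eta,x)].
\end{equation}
We write $\bP_\eta$ for its law when $\eta_0=\eta$, and $\bP_\rho$ when $\eta_0$ has law $\nu_\rho$. The \emph{environment process} is $\xi_t:=\theta_{-X_t}\eta_t$.

\begin{definition}
The \emph{preferred step} in the configuration $\eta$ is $e(\eta):=1-2\eta(0)$. The \emph{error rate} of the walker is
\[
\delta(\alpha):=\sup_{\eta\in\Omega}\Big[\big(1-\alpha(\eta,e(\eta))\big)^++\sum_{z\ne e(\eta)}\alpha(\eta,z)\Big].
\]
\end{definition}

Thus $\delta(\alpha)=0$ means that the walker makes only preferred steps, and does so at a rate of at least one.

\subsection{Microscopic characteristics}

Flip $\eta_0$ at the origin and let the new configuration evolve with the same clocks. At time $t$ it differs from $\eta_t$ at exactly one site $Q_t$. This is the \emph{second class particle}.

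We also use a variant, due to \citet{FP05}, which is a function of the trajectory $(\eta_t)$ alone. Let $Z_0$ be the first site $x\ge0$ with $\eta_0(x-1)=0$ and $\eta_0(x)=1$. Move $Z$ one step to the right when the particle at $Z$ jumps, and one step to the left when a particle jumps onto $Z-1$. Then $\eta_t(Z_t-1)=0$ and $\eta_t(Z_t)=1$ at all times.

\subsection{Coupling of the walker and the clocks}\label{sec:coupling}

Put $e=e(\xi_t)$. Call a ring of the bond between $X_t$ and $X_t+e$ \emph{idle} if these two sites have the same occupation. An idle ring leaves the environment unchanged, so we may use it to move the walker. At an idle ring the walker makes its preferred step with probability $1\wedge\alpha(\xi_t,e)$. The rest of the rate $\alpha(\xi_t,e)$, and all other jumps, are generated by independent randomness. The resulting process has generator \eqref{eq:gen}. We always use this construction, and $(\cF_t)$ is its filtration.

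An \emph{error} is a jump other than the preferred step, or an idle ring at which the walker does not move. Errors occur at a rate of at most $\delta(\alpha)$.

\section{Locking of the walker}\label{sec:results}

\subsection{Assumption on the rates}

Fix $\kappa\in(0,1/2]$. Below, $\delta_0>0$ is the constant provided by Theorem~\ref{thm:main}.

\begin{assumption}\label{ass}
The density satisfies $\rho\in[\kappa,1-\kappa]$, and the rates satisfy $\delta(\alpha)\le\delta_0$.
\end{assumption}

No symmetry, monotonicity or locality of $\alpha$ is required, and there is no relation between $\alpha$ and $\rho$. All the rates $\alpha(\eta,z)$ may be bounded away from zero.

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm:main}
There are constants $\delta_0,c,C>0$, depending only on $\kappa$, $R$ and $\Lambda$, such that under Assumption~\ref{ass}
\[
\sup_{t\ge0}\ \bP_\rho\big(|X_t-Q_t|+|X_t-Z_t|>m\big)\le Cm^{-c}\qquad\text{for all }m\ge1.
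\]
\end{theorem}

The bound for $Q_t$ refers to the coupling of Section~\ref{sec:coupling}. The bound for $Z_t$ involves only the process \eqref{eq:gen}. It says that, given the environment, the law of $X_t$ is concentrated within a bounded distance of the point $Z_t$. In particular, two conditionally independent walkers in the same environment stay at a tight distance from each other. This is so even if their rates differ, as long as both satisfy Assumption~\ref{ass}.

\subsection{Consequences for the walker}

We recall what is known about $Q_t$ under $\bP_\rho$. Its mean is $vt$. For $1\le m<3$ and large $t$, the $m$th absolute moment of $(Q_t-vt)/t^{2/3}$ is bounded away from $0$ and $\infty$ [\citet{BS10}]. The law of $(Q_t-vt)/(2\chi^{1/3}t^{2/3})$ converges to the law with density
\[
f_{\mathrm{KPZ}}(w)=\frac14\,\frac{d^2}{dw^2}\int s^2\,dF_w(s),
\]
where $F_w$ are the distributions of \citet{BR00}. This is proved in \citet{BFP14} for smooth test functions of compact support, and the moment bounds supply tightness. The density $f_{\mathrm{KPZ}}$ is the non-Gaussian scaling function of \citet{PS04}.

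\begin{theorem}\label{thm:walker}
Under Assumption~\ref{ass} the following statements hold with respect to $\bP_\rho$.
\begin{enumerate}
\item[(a)] $X_t/t\to1-2\rho$ almost surely.
\item[(b)] The random variable
\[
\frac{X_t-(1-2\rho)t}{2\chi^{1/3}t^{2/3}}
\]
converges in distribution to the law with density $f_{\mathrm{KPZ}}$, and
\[
\lim_{t\to\infty}t^{-4/3}\Var(X_t)=4\chi^{2/3}\int w^2f_{\mathrm{KPZ}}(w)\,dw\in(0,\infty).
\]
\item[(c)] $T^{-2/3}\sup_{t\le T}|X_t-Q_t|\to0$ in probability as $T\to\infty$.
\end{enumerate}
\end{theorem}

By (c), the walker and the second class particle also have the same scaling limit as processes. For the latter, see \citet{RaVi25}.

\section{Examples: Passive sliders}\label{sec:examples}

Let the walker make nearest-neighbor jumps and see only its own site. On an empty site it jumps to the right at rate $a_\circ$ and to the left at rate $b_\circ$. On an occupied site it jumps to the left at rate $a_\bullet$ and to the right at rate $b_\bullet$. Then
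\[
\delta(\alpha)=\max\big\{(1-a_\circ)^++b_\circ,\ (1-a_\bullet)^++b_\bullet\big\}.
\]

If $b_\circ=b_\bullet=0$, this is a continuous-time version of the passive slider of \citet{NBM05}. For all $a_\circ,a_\bullet\ge1$ the error rate vanishes, so our theorems hold at every density $\rho\in(0,1)$. This confirms the predicted dynamical exponent $3/2$ for these sliders.

If $b_\circ,b_\bullet>0$, the walker is uniformly elliptic. For $a_\circ,a_\bullet\ge1$ and small $b_\circ,b_\bullet$, the same walker is locked at all densities in $[\kappa,1-\kappa]$. Let $v_\circ=a_\circ-b_\circ$ and $v_\bullet=b_\bullet-a_\bullet$ be its local drifts. Since $X_t$ minus the integral of the local drift is a martingale, the fraction of time spent on particles converges to
\[
\frac{v_\circ-(1-2\rho)}{v_\circ-v_\bullet}.
\]
So the walker divides its time between particles and holes in exactly the proportion that produces the characteristic speed.

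Now apply a force, by adding $\lambda\ge0$ to both rightward rates. For small $\lambda$ the speed is still exactly $1-2\rho$. For $\lambda>1+\max\{a_\bullet,b_\circ\}$ both local drifts exceed one, and $\liminf_tX_t/t>1$. The walker therefore responds to a force only above a positive threshold, although its diffusivity is infinite.

\section{Proofs}\label{sec:proofs}

We first describe the idea. The deviation of the walker during a time interval will be measured by a \emph{defect}. Give lower priority to all particles ahead of the walker at the start of the interval. The defect is twice the number of these that are behind the walker at the end. Counting second class particles in this way goes back to \citet{FKS91} and \citet{BS10}. The defect grows only through errors and is subadditive in time, which by itself allows linear growth.

The natural size of height fluctuations over a time $n$ is $n^{1/3}$. We show that a defect much smaller than this is, with high probability, erased completely within a further time $n$. So the defect over $K$ consecutive blocks is typically bounded by that of the last block alone. This propagates a moment bound from scale $n$ to scale $Kn$, and a small error rate starts the induction. A second pass through the scales, from large to small, converts the bound on the defect into tightness.

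\medskip
Throughout, $\rho\in[\kappa,1-\kappa]$. The constants $c,C$ and the meaning of ``$n$ large'' depend only on $\kappa,R,\Lambda$. The scale $n$ is a large real number. An event is \emph{overwhelming} if it fails with probability $O(n^{-q})$ for every $q$, uniformly in the other parameters. We fix
\[
\eps=\tfrac1{100},\qquad p=100,\qquad K=10^{30},
\]
and set
\[
\sigma_n=n^{-1/3+\eps},\qquad r_n=\lfloor n^{2/3-3\eps}\rfloor,\qquad U_n=n^{1/6}.
\]

A \emph{height function} of $\eta$ is a function $h:\bZ\to\bZ$ with $h(x+1)-h(x)=1-2\eta(x)$. A ring of bond $x$ replaces $h(x)$ by $1+\min\{h(x-1),h(x+1)\}$. This raises a local minimum by $2$ and otherwise does nothing. Let $h_t$ be the height process of $\eta_t$, and let $d(x,s;\cdot,t)$ be the height process started at time $s$ from $|\cdot-x|$, with the same clocks. The update commutes with minima and with adding constants. This gives the variational formula of \citet{Sep99},
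\begin{equation}\label{eq:var}
h_t(y)=\min_x\,\{h_s(x)+d(x,s;y,t)\},\qquad s\le t,
\end{equation}
valid for every height process. The clocks preserve the order of particle configurations, so a nondecreasing difference of two height processes stays nondecreasing. In particular,
\begin{equation}\label{eq:quad}
y\mapsto d(x,s;y,t)-d(x',s;y,t)\quad\text{is nondecreasing if }x\le x'.
\end{equation}
By the update rule, $d(x,s;y,t)$ is the least number of nearest-neighbor steps of a path from $(x,s)$ to $(y,t)$ that is never at $z$ when clock $z$ rings; compare \citet{DV21}. Rotating space-time by half a turn shows that
\begin{equation}\label{eq:rot}
\big(d(x,0;y,t)\big)_{x\in\bZ}\ \text{ has the same law as }\ \big(d(0,0;y-x,t)\big)_{x\in\bZ}.
\end{equation}

\begin{definition}
We call $x$ a \emph{$u$-source} of $y$ over $[s,t]$ if $h_s(x)+d(x,s;y,t)\le h_t(y)+u$. Let $\Delta^+_{s,t}(z,y)$ be the least $u$ for which $y$ has a $u$-source in $(-\infty,z]$. Let $\Delta^-_{s,t}(z,y)$ be the least $u$ for which it has one in $(z,\infty)$. We say that $y$ has $u$-sources \emph{on both sides of} $z$ if both numbers are at most $u$. The \emph{defects} of the walker are
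\[
D^+(s,t):=\Delta^+_{s,t}(X_s,X_t),\qquad D^-(s,t):=\Delta^-_{s,t}(X_s,X_t+1).
\]
\end{definition}

By \eqref{eq:var}, $H^+_t:=h_t+\Delta^+_{s,t}(z,\cdot)$ is the height process obtained by emptying the sites $x\ge z$ at time $s$. Likewise $H^-_t:=h_t+\Delta^-_{s,t}(z,\cdot)$ is obtained by filling the sites $x\le z$. The corresponding configurations satisfy $\eta^+_t\le\eta_t\le\eta^-_t$. Hence $\Delta^+$ is nondecreasing in $y$ and $\Delta^-$ is nonincreasing in $y$, with steps of size at most $2$. Also $\min\{\Delta^+,\Delta^-\}=0$.

The map $\eta(x)\mapsto1-\eta(-x)$, $X\mapsto-X$ turns the model into one of the same kind, with density $1-\rho$ and the same $R$, $\Lambda$ and error rate. It sends $h(y)$ to $h(1-y)$ and exchanges $D^+$ with $D^-$. We refer to this as \emph{symmetry}.

\begin{lemma}\label{lem:defect}
Let $s\le t\le t'$.
\begin{enumerate}
\item[(a)] $D^+(s,t)$ is at most $2R$ times the number of errors in $(s,t]$.
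\item[(b)] Let $x\le X_t$ be a $D^+(t,t')$-source of $X_{t'}$ over $[t,t']$. Then
\[
D^+(s,t')\le\Delta^+_{s,t}(X_s,x)+D^+(t,t')\le D^+(s,t)+D^+(t,t').
\]
\item[(c)] For $Y=Q$ and for $Y=Z$, the point $Y_t$ has $2$-sources over $[s,t]$ on both sides of $Y_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $z=X_s$ and follow $(H^+_t-h_t)(X_t)$, which starts at $0$. A jump to the left does not increase it. A step to the right from an empty site does not change it, because that site is also empty in $\eta^+_t$. Any other jump is an error and adds at most $2R$.

The only ring that changes the heights at $X_t$ is that of bond $X_t$. If it raises $H^+$ but not $h$, then $X_t-1$ is occupied in $\eta^+$, hence in $\eta$, and $X_t$ is occupied in $\eta$. So the ring is idle. Either the walker steps to $X_t-1$, where the heights have not changed, or an error occurs and the defect grows by $2$.

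(b) Formula \eqref{eq:var} for $H^+$ gives $H^+_{t'}(X_{t'})\le H^+_t(x)+d(x,t;X_{t'},t')$. Subtracting $h_{t'}(X_{t'})$ gives the first inequality. The second follows from $x\le X_t$.

(c) Take $z=Y_s$. Let $Y=Q$. By symmetry we may assume $\eta_0(0)=1$, so that the flipped configuration is $\eta_t$ without the particle at $Q_t$. Its height is $h_t+2\cdot\ind_{\{\cdot>Q_t\}}$. This equals $\min\{H^+,h+2\}$ at time $s$, and therefore also at time $t$. Thus $\Delta^+$ vanishes at $Q_t$ and is positive at $Q_t+1$. Then $\Delta^-$ vanishes at $Q_t+1$, and is at most $2$ at $Q_t$.

Let $Y=Z$. Both $H^\pm-h$ vanish at $Z_s$ at time $s$. A ring of bond $Z_t$ changes none of the three heights, because $\eta^+_t(Z_t-1)=0$ and $\eta_t^-(Z_t)=1$. When $Z$ moves, $h_t(Z_t)$ grows by one and $H^\pm_t(Z_t)$ grows by at most one. So both differences remain $0$.
\end{proof}

The walker chooses its position depending on the environment, so $\xi_t$ need not have law $\nu_\rho$. We will instead work with a deterministic class of configurations which the environment process enters with high probability.

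A \emph{$w$-walk} is a two-sided random walk $S$ with $S(0)=0$ and independent steps $\pm1$ of mean $w$. We write $\bar S(x)=S(x)-wx$. By Hoeffding's inequality, the event
\begin{equation}\label{eq:rw1}
|\bar S(y)-\bar S(x)|\le\sqrt{|y-x|}\,\log n\qquad\text{for all }|x|,|y|\le n^3
\end{equation}
is overwhelming. Moreover,
\begin{equation}\label{eq:rw2}
\bP\Big(\sum_{0\le j\le\log n}2^{-j}|\bar S(4^j)|>500\log n\Big)\le n^{-400}.
\end{equation}
Indeed, the sum is at most $2\sum_jV_j$, where $V_0=|\bar S(1)|$ and $V_j=2^{-j}|\bar S(4^j)-\bar S(4^{j-1})|$. These variables are independent, and $\bE e^{2V_j}\le2e^2$.

\begin{definition}
Let $\mathcal I_n=\{j\in\bN:n^{2/3-5\eps/2}\le4^j\le n^{2/3-2\eps}\}$. A configuration with height function $h$ is \emph{$n$-regular} if $\bar h(x):=h(x)-h(0)-vx$ satisfies
\begin{enumerate}
\item[(R1)] $|\bar h(y)-\bar h(x)|\le n^{1/3}+\sigma_n|y-x|$ for $|x|,|y|\le n^2$;
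\item[(R2)] $|\bar h(x)|\le\sqrt{r_n}\,\log^2n$ for $|x|\le2r_n$;
\item[(R3)] $\sum_{j\in\mathcal I_n}2^{-j}|\bar h(4^j)|\le1001\log n$.
\end{enumerate}
\end{definition}

The proof of Theorem~\ref{thm:main} needs one estimate from integrable probability. For $i,j\ge1$, the time $T(i,j)$ at which $d(0,0;i-j,\cdot)$ reaches $i+j$ is a last passage time with independent exponential weights. It satisfies
\[
\bP\big(|T(i,j)-(\sqrt i+\sqrt j)^2|>u\,i^{1/3}\big)\le Ce^{-cu},\qquad 0\le u\le i^{2/3},
\]
uniformly for $i/j$ in a compact subset of $(0,\infty)$. This follows from the identification with the Laguerre ensemble in \citet{Joh00} and from Theorem~2 of \citet{LR10}. Solving for the height, we find that for $t\in[n/2,Kn]$ the following event is overwhelming:
\begin{equation}\label{eq:shape}
\Big|d(x,0;y,t)-\frac{t^2+(y-x)^2}{2t}\Big|\le n^{1/3+\eps}\quad\text{for all }|y|\le n^2,\ |y-x|\le(1-\kappa/4)t.
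\end{equation}

\begin{lemma}\label{lem:local}
Let $h_0$ satisfy {\rm(R1)} and let $t\in[n/2,Kn]$. With overwhelming probability, for all $|y|\le n^2/2$, every $n^{1/3}$-source $x$ of $y$ over $[0,t]$ satisfies
\[
|y-vt-x|\le3t\sigma_n.
\]
This remains true with any slope in $[-1+\kappa,1-\kappa]$ in place of $v$, and with any fixed smaller positive value of $\eps$.
\end{lemma}

\begin{proof}
Work on the event \eqref{eq:shape}. Let $F(x)=h_0(x)+d(x,0;y,t)$, $x_0=\lfloor y-vt\rfloor$, $a=|y-vt-x|$ and $m=\lfloor(1-\kappa/4)t\rfloor$. We have the identity
\[
vx+\frac{t^2+(y-x)^2}{2t}=vy+\frac{(1-v^2)t}2+\frac{a^2}{2t}.
\]
If $|y-x|\le m$ and $a>3t\sigma_n$, then it gives, with (R1),
\[
F(x)-F(x_0)\ge\frac{a^2}{2t}-\sigma_na-4n^{1/3+\eps}\ge\tfrac32t\sigma_n^2-4n^{1/3+\eps}>n^{1/3}.
\]
If $|y-x|>m$, let $x'=y\pm m$ lie on the same side of $y$ as $x$. Then $F(x)\ge h_0(x)+|y-x|\ge h_0(x')+m$, and
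\[
F(x)-F(x_0)\ge(1-|v|)\Big(m-\frac{1+|v|}2\,t\Big)-o(t)\ge\frac{\kappa^2}4t-o(t)>n^{1/3}.\qedhere
\]
\end{proof}

Next we compare with equilibrium at nearby densities, following the method of \citet{CaPi15}. Say that a random height function is \emph{$(w,\sigma)$-squeezed} on an interval if it can be coupled with a $(w-\sigma)$-walk and a $(w+\sigma)$-walk so that, with overwhelming probability, each of its steps in the interval lies between the corresponding steps of the two walks.

\begin{lemma}\label{lem:squeeze}
Let $t\in[n/2,Kn]$.
\begin{enumerate}
\item[(a)] If $h_0$ satisfies {\rm(R1)}, then $h_t$ is $(v,7\sigma_n)$-squeezed on $[-n^2/4,n^2/4]$.
\item[(b)] If $|y-vt|\le5t\sigma_n$, then $d(\cdot,0;y,t)$ is $(-v,20\sigma_n)$-squeezed on $[-8t\sigma_n,8t\sigma_n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $g_0$ be an independent $(v+7\sigma_n)$-walk and let it evolve with the same clocks. By stationarity, $g_t-g_t(0)$ is again such a walk. By \eqref{eq:rw1}, with overwhelming probability $g_0$ satisfies (R1) with its own slope. Let $x$ be a minimizer in \eqref{eq:var} for $h_t(y)$, and $x'$ one for $g_t(y+1)$. By Lemma~\ref{lem:local}, $x'\le y+1-vt-4t\sigma_n<x$. Hence \eqref{eq:quad} gives
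\begin{align*}
h_t(y+1)-h_t(y)&\le d(x,0;y+1,t)-d(x,0;y,t)\\
&\le d(x',0;y+1,t)-d(x',0;y,t)\le g_t(y+1)-g_t(y).
\end{align*}
The lower bound is obtained with slope $v-7\sigma_n$ and the roles exchanged.

(b) By \eqref{eq:rot} it suffices to show that $d(0,0;\cdot,t)$ is $(v,20\sigma_n)$-squeezed within distance $14t\sigma_n$ of $vt$. For this process $0$ is always a minimizer. In that range, by Lemma~\ref{lem:local}, the minimizers for slope $v+20\sigma_n$ are negative and those for slope $v-20\sigma_n$ are positive. Conclude as in (a).
\end{proof}

\begin{lemma}\label{lem:regular}
{\rm(a)} If $\eta$ is $Kn$-regular and $s\in[Kn/2,2Kn]$, then
\[
\bP_\eta(\xi_s\text{ is not $n$-regular})\le n^{-300}.
\]
{\rm(b)} For all $s\ge0$ we have $\bP_\rho(\xi_s\text{ is not $n$-regular})\le2n^{-300}$.
\end{lemma}

\begin{proof}
(a) Apply Lemma~\ref{lem:squeeze}(a) at scale $Kn$, and note that $7\sigma_{Kn}\le\sigma_n/2$. We obtain two walks $S^\pm$ such that, with overwhelming probability,
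\[
|\bar h_s(y)-\bar h_s(x)|\le\tfrac12\sigma_n|y-x|+\sum_\pm|\bar S^\pm(y)-\bar S^\pm(x)|,\qquad|x|,|y|\le2n^2.
\]
Consider all shifts $\theta_{-z}\eta_s$ with $|z|\le n^{3/2}$. Conditions (R1) and (R2) follow from \eqref{eq:rw1}, because $2\sqrt m\log n\le\sigma_nm/2+2\sigma_n^{-1}\log^2n$. Condition (R3) follows from $\sigma_n2^j\le1$ on $\mathcal I_n$, from \eqref{eq:rw2} and from a union bound over $z$. Finally, the event $|X_s|\le n^{3/2}$ is overwhelming.

(b) Denote the probability by $\pi(s,n)$. Under $\bP_\rho$, the function $h_s-h_s(0)$ is itself a $v$-walk. So the argument just given shows that $\pi(s,n)\le n^{-300}$ for $s\le Kn$. For $s>Kn$, part (a) and the Markov property give $\pi(s,n)\le n^{-300}+\pi(s-Kn,Kn)$. Iterate this.
\end{proof}

To erase a defect we must exclude near ties between distant sources. For this we use an elementary monotonicity of the law of the TASEP with step initial condition. Let $\mathcal Y$ be the countable set of height functions $w\ge|\cdot|$ that agree with $|\cdot|$ outside a finite set.

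\begin{lemma}\label{lem:monotone}
Let $P_t(w)=\bP(d(0,0;\cdot,t)=w)$. If $w',w\in\mathcal Y$ and $w'\le w$, then $P_t(w')\ge P_t(w)$.
\end{lemma}

\begin{proof}
Let $\mathcal M(w)$ be the set of local maxima of $w$. For $x\in\mathcal M(w)$, let $w^x\in\mathcal Y$ be $w$ lowered by $2$ at $x$. Since $w$ has $|\mathcal M(w)|+1$ local minima, the forward equation for $u_t(w)=e^tP_t(w)$ reads
\[
\frac{d}{dt}u_t(w)=\sum_{x\in\mathcal M(w)}\big(u_t(w^x)-u_t(w)\big),\qquad u_0(w)=\ind_{\{w=|\cdot|\}}.
\]
This is the backward equation of the finite chain which starts from $w$ and lowers each local maximum at rate one. So $u_t(w)$ is the probability that this chain has reached $|\cdot|$ by time $t$. Its update rule $w(x)\mapsto\max\{w(x-1),w(x+1)\}-1$ preserves the order of height functions. Hence $u_t$ is nonincreasing in $w$.
\end{proof}

The next lemma breaks ties by a cheap modification of the randomness. Arguments of this type are familiar in first passage percolation; see for example \citet{DEP24}.

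\begin{lemma}\label{lem:ties}
Let $h_0$ be deterministic, $t\in[n,Kn]$, $|y-vt|\le3t\sigma_n$ and $\ell=\lceil6t\sigma_n\rceil$. The probability that, over $[0,t]$, the point $y$ has a $0$-source in $[r_n,\ell]$ and a $U_n$-source in $(-\infty,0]$ is at most $Cn^{-1/12}$. The same holds with the sets $[-\ell,-r_n]$ and $[0,\infty)$.
\end{lemma}

\begin{proof}
Write $r=r_n$, $M=\lfloor n^{1/4}\rfloor$ and $W=d(\cdot,0;y,t)$. For a possible value $w$ of $W$, put
\[
\Gamma(w)=\min_{x\le0}(h_0+w)(x)-\min_x(h_0+w)(x).
\]
The event in question is $\{W\in\mathcal E\}$, where $\mathcal E$ is the set of $w$ such that $\Gamma(w)\le U_n$ and $h_0+w$ has a minimizer in $[r,\ell]$.

Let $u_1$ and $u_2$ be the numbers of upward steps of $w$ in the windows $[0,r]$ and $[\ell,\ell+r]$. Let $\mathcal B$ be the set of $w$ with
\[
|u_1-\rho r|\le r/M,\qquad|u_2-\rho r|\le r/M,\qquad w\ge|y-\cdot|+2M\ \text{ on }[0,\ell+r].
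\]
By Lemma~\ref{lem:squeeze}(b), \eqref{eq:rw1} and \eqref{eq:shape}, the event $\{W\in\mathcal B\}$ is overwhelming.

Fix $1\le k\le M$ and $w\in\mathcal E\cap\mathcal B$. Reverse $k$ upward steps in the first window and $k$ downward steps in the second. The resulting function $w'$ equals $w$ outside $(0,\ell+r)$, equals $w-2k$ on $[r,\ell]$, and lies between $w-2k$ and $w$ everywhere. Therefore $\Gamma(w')=\Gamma(w)+2k$. Also $w'\ge|y-\cdot|$, so \eqref{eq:rot} and Lemma~\ref{lem:monotone} give $\bP(W=w')\ge\bP(W=w)$.

Each $w$ has $\binom{u_1}k\binom{r-u_2}k$ images. An image determines $u_1$ and $u_2$, and has at most $\binom{r-u_1+k}k\binom{u_2+k}k$ preimages. Since $k\le M\le r/M$, the second number divided by the first is at most
\[
\Big(\frac{(r-u_1+k)(u_2+k)}{(u_1-k)(r-u_2-k)}\Big)^k\le(1+C/M)^M\le C.
\]
Distributing the probability of each $w$ equally over its images, we get
\[
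\bP(W\in\mathcal E\cap\mathcal B)\le C\,\bP\big(2k\le\Gamma(W)\le2k+U_n\big).
\]
Averaging over $k$ gives the bound $CU_n/M\le Cn^{-1/12}$. For the second statement, reflect the windows about the origin.
\end{proof}

We now define the event on which defects are erased. For $s<t$, let $G_n(s,t)$ be the event that the following three statements hold. In them, sources are taken over $[s,t]$ and $y$ ranges over $|y-X_s|\le n^{3/2}$.
\begin{enumerate}
\item[(G0)] $|X_t-X_s|\le n^{3/2}/2$.
\item[(G1)] No $y$ has a $U_n$-source in $[X_s-2r_n,X_s+2r_n]$.
\item[(G2)] The set $J$ of those $y$ that have $U_n$-sources on both sides of $X_s$ has fewer than $r_n$ points.
\end{enumerate}
By the monotonicity of $\Delta^\pm$, the set $J$ is always an interval.

\begin{proposition}\label{prop:good}
If $t-s\in[n,Kn]$, then on the event that $\xi_s$ is $n$-regular,
\[
\bP\big(G_n(s,t)^c\mid\cF_s\big)\le n^{-c}.
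\]
\end{proposition}

\begin{proof}
By the Markov property we may take $s=0$ and an $n$-regular $\eta_0$. Both (G0) and the conclusion of Lemma~\ref{lem:local} are overwhelming, and we assume that they hold.

Suppose that (G1) fails, so that some $y$ has a $U_n$-source $x$ with $|x|\le2r_n$. Then $y\ge y_-:=\lfloor vt-4t\sigma_n\rfloor$. Put $W=d(\cdot,0;y_-,t)$. By \eqref{eq:quad}, every $x'\ge x$ satisfies
\[
-U_n\le h_0(x')-h_0(x)+d(x',0;y,t)-d(x,0;y,t)\le h_0(x')-h_0(x)+W(x')-W(x).
\]
Let $S$ be the $(-v+20\sigma_n)$-walk of Lemma~\ref{lem:squeeze}(b). Discarding an event of probability $O(n^{-400})$, we assume that its steps dominate those of $W$ on $[-8t\sigma_n,8t\sigma_n]$, that \eqref{eq:rw1} holds, and that the sum in \eqref{eq:rw2} is at most $500\log n$.

Take $x'=4^j$ with $j\in\mathcal I_n$. Each of $U_n$, $|\bar h_0(x)|$ and $|\bar S(x)|$ is at most $2^j$, and $20\sigma_n(x'-x)\le40\cdot2^j$. Hence
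\begin{equation}\label{eq:persist}
\bar h_0(4^j)+\bar S(4^j)\ge-43\cdot2^j\qquad\text{for all }j\in\mathcal I_n.
\end{equation}
Call $j\in\mathcal I_n$ \emph{low} if $\bar h_0(4^j)\le A2^j$ and $\bar S(4^{j-1})\le A2^j$. We have $|\mathcal I_n|\ge c\log n$. By (R3) and the bound on the sum in \eqref{eq:rw2}, we can fix the constant $A$ so that at least half of the indices are low.

Whether $j$ is low is determined by $S$ on $[0,4^{j-1}]$. Given this part of $S$, a low index violates \eqref{eq:persist} with probability at least some $c_1>0$, by the Berry--Esseen theorem. So the probability that \eqref{eq:persist} holds and at least half of the indices are low is at most $(1-c_1)^{|\mathcal I_n|/2}\le n^{-c}$. This settles (G1).

Now assume (G1), and let $y\in J$. Since $y$ has sources on both sides of $0$, Lemma~\ref{lem:local} gives $|y-vt|\le3t\sigma_n$. By the same lemma its $0$-sources lie in $[-\ell,\ell]$, and by (G1) they lie outside $[-r_n,r_n]$. So one of the two events of Lemma~\ref{lem:ties} occurs for $y$. If (G2) fails, then $J$ contains a multiple of $r_n$. There are at most $Cn^{4\eps}$ such multiples within distance $3t\sigma_n$ of $vt$. A union bound gives the estimate $Cn^{4\eps-1/12}$, and $4\eps<1/12$.
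\end{proof}

We come to the induction over scales. Let $\mathcal H(n)$ be the statement
\[
\|D^+(n,2n)\|_{L^p(\bP_\eta)}\le n^{1/10}\qquad\text{for every $n$-regular }\eta.
\]
The initial waiting time gives the environment process time to become regular on the next smaller scale.

\begin{proposition}\label{prop:induction}
There is $n_0=n_0(\kappa,R,\Lambda)$ such that $\mathcal H(n)$ implies $\mathcal H(Kn)$ for all $n\ge n_0$.
\end{proposition}

\begin{proof}
Let $\eta$ be $Kn$-regular. Put $t_i=Kn+in$ for $-1\le i\le K$, and
\[
D=D^+(t_0,t_K),\qquad D_i=D^+(t_{i-1},t_i),\qquad\Sigma=\sum_{i=1}^KD_i,\qquad B=K^{1/p}n^{1/10}.
\]
By Lemma~\ref{lem:defect}(b), $D\le\Sigma$. Let $\mathcal A$ be the event that all $\xi_{t_i}$ are $n$-regular, and let $G=G_n(t_0,t_{K-1})\cap G_n(t_{K-1},t_K)$. Lemma~\ref{lem:regular}(a) and Proposition~\ref{prop:good} give
\begin{equation}\label{eq:bad}
\bP_\eta(\mathcal A^c)\le Cn^{-300},\qquad\bP_\eta(\mathcal A\setminus G)\le2n^{-c}.
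\end{equation}

\emph{Large defects.} Let $\zeta_i=D_i$ if $D_i>B$ and $\xi_{t_{i-2}}$ is $n$-regular, and let $\zeta_i=0$ otherwise. Then $\zeta_i$ is $\cF_{t_i}$-measurable. By $\mathcal H(n)$ and the Markov property,
\[
\bE_\eta[\zeta_i^m\mid\cF_{t_{i-2}}]\le n^{p/10}B^{m-p}=B^m/K,\qquad m=1,\dots,p.
\]
As in the proof of Rosenthal's inequality, expand the $p$th power of the sum over even $i$, and group the $p$ factors according to which indices coincide. By successive conditioning, a partition into blocks of sizes $m_1,\dots,m_k$ contributes at most $K^k\prod_l(B^{m_l}/K)=B^p$. There are at most $p^p$ partitions. The same applies to odd $i$, so $\Sigma':=\sum_i\zeta_i$ satisfies $\|\Sigma'\|_p\le2pB$.

On $\mathcal A$ we have $\Sigma\le\Sigma'+KB$. Hence $D\le2\Sigma'$ on $\mathcal A\cap\{\Sigma>2KB\}$.

\emph{Small defects.} Suppose that $G$ occurs and $\Sigma\le2KB$. For large $n$ we have $2KB\le U_n$. We claim that $D\le D_K$.

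Write $z=X_{t_{K-1}}$ and $\Delta=\Delta^+_{t_0,t_{K-1}}(X_{t_0},\cdot)$. Let $x\le z$ be a $D_K$-source of $X_{t_K}$ over $[t_{K-1},t_K]$. By (G0) and (G1) for that interval, $x<z-2r_n$. If $\Delta(x)>0$, then by monotonicity
\[
0<\Delta(y)\le\Delta(z)=D^+(t_0,t_{K-1})\le\Sigma\le U_n\qquad\text{for all }y\in[z-r_n,z].
\]
Over $[t_0,t_{K-1}]$, each such $y$ then has a $U_n$-source in $(-\infty,X_{t_0}]$ and a $0$-source in $(X_{t_0},\infty)$. This contradicts (G0) and (G2) for that interval. So $\Delta(x)=0$, and Lemma~\ref{lem:defect}(b) proves the claim.

\emph{Conclusion.} We have shown that
\[
D\le2\Sigma'+D_K\ind_{\mathcal A}+2KB\,\ind_{\mathcal A\setminus G}+D\ind_{\mathcal A^c}.
\]
The first term has $L^p$-norm at most $400B$, and the second at most $n^{1/10}\le B$. By Lemma~\ref{lem:defect}(a) and $\delta(\alpha)\le\Lambda+1$, we have $\|D\|_{2p}\le Cn$. So by \eqref{eq:bad} and the Cauchy--Schwarz inequality, each of the last two terms has norm at most $B$ for large $n$. Therefore
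\[
\|D\|_p\le403\,K^{1/100}n^{1/10}\le(Kn)^{1/10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\delta_0$ so that $2R$ times a Poisson variable of mean $\delta_0Kn_0$ has $L^p$-norm at most one. By Lemma~\ref{lem:defect}(a), $\mathcal H(n)$ holds for $n\in[n_0,Kn_0]$. By Proposition~\ref{prop:induction} it holds for all $n\ge n_0$. This is the only use of the smallness of $\delta(\alpha)$.

From now on we work under $\bP_\rho$. For $s\ge n\ge n_0$, condition on $\cF_{s-n}$ and use $\mathcal H(n)$. The event that $\xi_{s-n}$ is not $n$-regular is handled by Lemma~\ref{lem:regular}(b) and the Cauchy--Schwarz inequality, as above. This gives $\|D^+(s,s+n)\|_p\le Cn^{1/10}$. For general $s$, split $[s,s+n]$ into the intervals $[s+2^{-j}n,s+2^{1-j}n]$ of length at least $n_0$ and an initial interval of length at most $2n_0$. Subadditivity and symmetry yield
\begin{equation}\label{eq:moment}
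\|D^\pm(s,s+n)\|_p\le Cn^{1/10}\qquad\text{for all }s\ge0,\ n\ge1.
\end{equation}

Let $Y$ be $Q$ or $Z$. It makes steps $\pm1$ at a total rate of at most $2$, and $Y_0$ has an exponential tail. It suffices to prove that $\bP_\rho(|X_t-Y_t|>m^2)\le Cm^{-c}$ for large $m$. This is clear for $t<2m$, so let $t\ge2m$.

Put $n_k=2^{-k}t$ and $s_k=t-n_k$, so that $s_0=0$ and $s_k-s_{k-1}=n_k$. Let $k_*$ be the last $k$ with $n_k\ge m$. Consider the event that $|Y_0|\le2r_{n_1}$ and that, for every $1\le k\le k_*$,
\[
G_{n_k}(s_{k-1},s_k)\text{ occurs},\qquad D^\pm(s_{k-1},s_k)\le U_{n_k}-2,\qquad|Y_{s_k}-Y_{s_{k-1}}|\le n_k^{3/2}/2.
\]
By Lemma~\ref{lem:regular}(b), Proposition~\ref{prop:good} and \eqref{eq:moment}, it fails with probability at most $C\sum_{k\le k_*}n_k^{-c}\le Cm^{-c}$.

On this event, suppose that $|Y_{s_{k-1}}-X_{s_{k-1}}|\le2r_{n_k}$, as is the case for $k=1$. By Lemma~\ref{lem:defect}(c), the point $Y_{s_k}$ has $2$-sources $x\le Y_{s_{k-1}}<x'$ over $[s_{k-1},s_k]$. By (G1), neither lies within distance $2r_{n_k}$ of $X_{s_{k-1}}$. Hence $x<X_{s_{k-1}}<x'$, and $Y_{s_k}$ belongs to the interval $J$ of (G2). The bound on the defects shows that $X_{s_k}\in J$ as well. Thus
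\[
|Y_{s_k}-X_{s_k}|<r_{n_k}\le2r_{n_{k+1}}.
\]
By induction this holds for $k=k_*$, where the distance is less than $2m$. The remaining time $n_{k_*}$ is also less than $2m$. Since the jump rates are bounded, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walker}]
Let $c\le1$ be the exponent of Theorem~\ref{thm:main}, and put $\gamma=c/100$. We first show that for $Y=X$ and $Y=Q$,
\begin{equation}\label{eq:tail}
\bP_\rho\big(|Y_{s+n}-Y_s-vn|>3n^{2/3+\gamma}\big)\le Cn^{-20},\qquad 0\le s\le n^2.
\end{equation}
The function $h_s-h_s(0)$ is a $v$-walk. By \eqref{eq:rw1}, with overwhelming probability its shifts by all $|z|\le n^{5/2}$ satisfy (R1) with $\gamma$ in place of $\eps$. The events $|Y_s|\le n^{5/2}$ and $|Y_{s+n}-Y_s|\le n^2/2$ are also overwhelming. By \eqref{eq:moment} for $X$, and by Lemma~\ref{lem:defect}(c) for $Q$, the point $Y_{s+n}$ has $n^{1/3}$-sources on both sides of $Y_s$, except with probability $Cn^{-20}$. Now Lemma~\ref{lem:local}, applied conditionally on $\cF_s$, gives \eqref{eq:tail}.

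(a) Apply \eqref{eq:tail} with $s=0$ and the Borel--Cantelli lemma at integer times. The bound on the jump rates controls the times in between.

(b) Split the expectation according to whether $|X_t-Q_t|$ is at most $t^{1/2}$, lies in $(t^{1/2},6t^{2/3+\gamma}]$, or is larger. By Theorem~\ref{thm:main}, \eqref{eq:tail} and $\|X_t-Q_t\|_4\le Ct$,
\[
\bE_\rho|X_t-Q_t|^2\le t+Ct^{4/3+2\gamma-c/2}+Ct^2\,t^{-10}=o(t^{4/3}).
\]
Both assertions now follow from the facts about $Q_t$ recalled before the theorem. The bound on its moments of order less than $3$ gives the uniform integrability needed for the variance.

(c) Let $m=\lceil T^{1-c/4}\rceil$. By Theorem~\ref{thm:main}, with probability at least $1-CT^{-c/4}$ we have $|X_s-Q_s|\le T^{1/2}$ at all multiples $s\le T$ of $m$. Given an integer $t\le T$, let $s\le t$ be the last such multiple. If $t-s\ge T^{1/2}$, then by \eqref{eq:tail}, outside an event of probability $CT^{-10}$,
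\[
|(X_t-Q_t)-(X_s-Q_s)|\le6m^{2/3+\gamma}=o(T^{2/3}).
\]
Take a union bound over $t$. Finally, with probability tending to one, neither $X$ nor $Q$ moves by more than $T^{3/5}$ in any subinterval of $[0,T]$ of length $T^{1/2}$. This covers the remaining times.
\end{proof}

\end{document}
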